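\documentclass[oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathtools,amssymb,enumitem}
\setlist[enumerate,1]{label=\textnormal{(\roman*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mot}{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Mixed Tate motives and coverings of the line]{Mixed Tate motives and iterated integrals on coverings of degree $2^{n}$ or $3^{n}$}
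\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\in\{2,3\}$ and let $N$ be a power of $p$. Hirose proved that the cyclotomic multiple zeta values of level $N$ span the motivic periods of mixed Tate motives over $\Z[\mu_N,\frac1p]$. We view this as a theorem on cyclic coverings of the projective line, and extend it to genus zero coverings whose monodromy group is any $p$-group. Their iterated integrals are always linearly independent, and form a basis under a condition on the field of definition. We obtain explicit bases of the periods over $\Z[\mu_{3\cdot2^m},\frac12]$ for $m\ge2$, over several non-abelian fields, and, by a variant of the argument, over all the real rings $\Z[\cos\frac{2\pi}{2^m},\frac12]$. The underlying result is that the Galois group of the maximal pro-$p$ extension of $\Q(\mu_q)$ unramified outside $p$, where $q=6-p$, acts simply transitively on the pro-$p$ paths from $0$ to $\zeta_q$ on $\mathbb P^1\setminus\{0,1,\infty\}$. This also answers a question of Anderson and Ihara for $p=2$.
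\end{abstract}

\maketitle

\section{Introduction}

\subsection{Periods of mixed Tate motives}

Goncharov conjectured that iterated integrals on the projective line account for all periods of mixed Tate motives over a number field. Kupers, Rudenko and Sierra \cite{KRS} have recently proved this. A finer problem is to fix the ramification and to ask for a single punctured line, with that same ramification, which gives all the periods. Few solutions are known.

We fix some notation. Let $K\subset\mathbb C$ be a number field and $p$ a prime. Put $q=4$ if $p=2$ and $q=p$ otherwise, and put $\zeta_N=e^{2\pi i/N}$. We write
\[
\cH(K,p)=\bigoplus_{k\ge0}\cH_k(K,p)
\]
for the ring of effective motivic periods of mixed Tate motives over $\cO_K[\frac1p]$, graded by the weight. It contains $(2\pi i)^{\mot}$. If $K\subset\mathbb R$, then $\cH^+(K,p)$ is the subring fixed by complex conjugation. Let $S\subset K$ be a finite set containing $0$, let $b\in K\setminus S$, and let $\gamma$ be a path in $\mathbb C\setminus S$ from the tangent vector $1$ at $0$ to $b$. For $a_1,\dots,a_k\in S$, we write $I^{\mot}_\gamma(0;a_1,\dots,a_k;b)$ for the motivic lift of the regularized integral
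\[
\int_{0<t_1<\dots<t_k<1}\ \prod_{j=1}^k\frac{d\gamma(t_j)}{\gamma(t_j)-a_j}.
\]

The classical case is $\mathbb P^1\setminus\{0,\mu_N,\infty\}$. Its iterated integrals give all the periods for $N\in\{2,3,4,8\}$ by Deligne \cite{De10}, and all the periods over $\Z$ for $N=1$ by Brown \cite{Br}. For a prime $N\geq5$ they do not, by Goncharov \cite{Go}. Our starting point is the following result.

\begin{thm}[Hirose, \cite{Hi}]\label{thm:hirose}
Let $p\in\{2,3\}$ and let $N\geq3$ be a power of $p$. Then the motivic iterated integrals on $\mathbb P^1\setminus\{0,\mu_N,\infty\}$ span $\cH(\Q(\mu_N),p)$.
\end{thm}

We generalize Theorem \ref{thm:hirose} by replacing the cyclic covering $z\mapsto z^n$ with an arbitrary covering of the following kind.

\begin{defn}
A \emph{triple} $(K_0,S_0,b_0)$ consists of a number field $K_0$, a finite set $S_0\subset K_0$ containing $0$, and a point $b_0\in K_0\setminus S_0$. Let $\Delta\subset K_0^\times$ be the group generated by the nonzero differences of elements of $S_0$.
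\begin{enumerate}
\item The triple is \emph{good} if the nonzero differences of elements of $S_0\cup\{b_0\}$ are units of $\cO_{K_0}[\frac1p]$.
\item The triple is \emph{$p$-independent} if $\mu_q\subset K_0$ and the elements $b_0-s$ $(s\in S_0)$ are linearly independent in the $\F_p$-vector space $K_0^\times/K_0^{\times p}\Delta$.
\item A \emph{$p$-covering} of the triple is a rational function $f\in\bar\Q(z)$ which is unramified outside $S_0\cup\{\infty\}$ and whose monodromy group is a $p$-group. We normalize the coordinate $z$ so that $f(\infty)\in S_0\cup\{\infty\}$ and $f(z)=z^e+O(z^{e+1})$ at $0$, with $e\geq1$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
Let $f$ be a $p$-covering of a $p$-independent triple $(K_0,S_0,b_0)$. Put $S=f^{-1}(S_0\cup\{\infty\})\setminus\{\infty\}$. Choose $b\in f^{-1}(b_0)$ and a path $\gamma$ from $0$ to $b$.
\begin{enumerate}
\item The elements
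\begin{equation}\label{eq:words}
I^{\mot}_\gamma(0;a_1,\dots,a_k;b)\qquad(k\geq0,\ a_1,\dots,a_k\in S)
\end{equation}
are linearly independent over $\Q$.
\item Suppose that the triple is good. Let $K$ be a number field containing $K_0$, $S$ and $b$, with only one prime above $p$. Then the elements \eqref{eq:words} lie in $\cH(K,p)$. They form a basis of it if and only if $[K:\Q]=2(\#S-1)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:examples}
In each row of the following table, the elements \eqref{eq:words} form a basis of $\cH(K,p)$. Here $n\geq1$ is any power of $p$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|c}
 & p & K & S & b\\ \hline
\mathrm{(a)} & 2,3 & \Q(\mu_{qn}) & \{0\}\cup\mu_n & \text{any generator of }\mu_{qn}\\
\mathrm{(b)} & 2 & \Q(\mu_{12n}) & \{0\}\cup\mu_n\cup\zeta_{6n}\mu_n & \zeta_{4n}\\
\mathrm{(c)} & 2,3 & \Q(\sqrt[n]{1-\zeta_q}),\ \ n\mid q & \{0\}\cup\mu_n & \sqrt[n]{1-\zeta_q}\\
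\mathrm{(d)} & 2 & \Q(\zeta_8,\sqrt{1+i}) & \{0,\pm2,\pm2i\} & 2\zeta_8^{-1}+2i\sqrt{1+i}
\end{array}
\]
\end{cor}

Row (a) is Theorem \ref{thm:hirose}. It also gives Hirose's depth-graded basis (Remark \ref{rem:depth}). In row (b) the prime $3$ is not inverted. The fields in row (c) with $n>1$ and in row (d) are not abelian over $\Q$.

Our second result treats the maximal real subfields, using the dihedral coverings given by Chebyshev polynomials.

\begin{thm}\label{thm:real}
Let $N\geq4$ be a power of $2$, let $K=\Q(\cos\frac{2\pi}N)$, and put
\[
\Sigma_N=\left\{\sin^2\tfrac{2\pi j}{N}\ \middle|\ 0\leq j\leq N/4\right\}.
\]
For $k\geq0$, a $\Q$-basis of $\cH^+_k(K,2)$ is given by the following integrals along the straight path:
\[
\left\{I^{\mot}\left(0;a_1,\dots,a_k;\sin^2\tfrac\pi N\right)\ \middle|\
\begin{gathered}a_1,\dots,a_k\in\Sigma_N,\\ \text{if }a_j=0\text{, then }j>1\text{ and }a_{j-1}=1\end{gathered}\right\}.
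\]
\end{thm}

For $N=4$, the ring is the one in Deligne's theorem on $\Z[\frac12]$. The basis then consists, up to sign, of the multiple polylogarithms $\mathrm{Li}_{k_1,\dots,k_d}(\frac12)$ with $k_j\in\{1,2\}$ (compare Zlobin \cite{Zl}). A different family of iterated integrals over real cyclotomic fields is studied by Cao and Furusho \cite{CF}.

\subsection{The Galois action on pro-$p$ paths}

Let $\Omega_p$ be the maximal pro-$p$ extension of $\Q(\mu_q)$ unramified outside $p$. The following statement, in which no level appears, lies behind Theorem \ref{thm:hirose} for all $N$ at once.

\begin{thm}\label{thm:simple}
Let $p\in\{2,3\}$. Then $\Gal(\Omega_p/\Q(\mu_q))$ acts simply transitively on the set of pro-$p$ paths on $\mathbb P^1\setminus\{0,1,\infty\}$ from the tangent vector $1$ at $0$ to the point $\zeta_q$.
\end{thm}

Anderson and Ihara \cite{AI} asked whether $\Omega_p$ is the field cut out by the outer Galois action on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$. For odd regular $p$ this follows from the work of Sharifi \cite{Sh} and Brown \cite{Br}. We do not know of an earlier proof for $p=2$.

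\begin{cor}\label{cor:AI}
For $p\in\{2,3\}$, the kernel of the outer action of $\Gal(\bar\Q/\Q)$ on the pro-$p$ fundamental group of $\mathbb P^1_{\bar\Q}\setminus\{0,1,\infty\}$ is $\Gal(\bar\Q/\Omega_p)$.
\end{cor}

The idea of reducing modulo $p$, so that the Galois action becomes concatenation of words, is Deligne's \cite{De10}. It was developed on the $\ell$-adic side by Wojtkowiak \cite{Wo}, and Hirose carried it through for each level $2^n$ and $3^n$ by a combinatorial nilpotence argument. We apply it to the profinite Galois group itself, and only at the lowest level. The orbit of a path turns out to be open, and this property is inherited by every $p$-covering. The depth filtration is not needed, so the punctures need not be roots of unity. Genus zero coverings are used in a similar way in \cite{AI}, and the structure of $\Gal(\Omega_p/\Q(\mu_q))$ is used in \cite{Sh}. The limits of the method are discussed in Section \ref{sec:obs}.

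\section{Preliminaries}

In this section we recall the dimensions of the spaces of periods and the formulas for the Galois action on paths.

\begin{lem}\label{lem:dim}
Suppose that $K$ has only one prime above $p$.
\begin{enumerate}
\item If $K$ is totally imaginary of degree $2r$, then $\dim\cH_k(K,p)=(r+1)^k$.
\item If $K$ is totally real of degree $r$, then $\sum_k\dim\cH^+_k(K,p)\,t^k=(1-rt-t^2)^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Sections 1 and 2]{DG} (see also \cite{Gl}), there is a graded isomorphism $\cH(K,p)\simeq\cA\otimes\Q[(2\pi i)^{\mot}]$. In the real case, $\cH^+(K,p)$ corresponds to the even powers of $(2\pi i)^{\mot}$. Here $\cA$ is the tensor coalgebra on $\bigoplus_{k\geq1}K_{2k-1}(\cO_K[\frac1p])\otimes\Q$. By the theorems of Dirichlet and Borel, this direct sum has Hilbert series $rt/(1-t)$ in case (i) and $rt/(1-t^2)$ in case (ii). The lemma follows.
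\end{proof}

Let $(K,S,b)$ be a triple. Put $G_K=\Gal(\bar\Q/K)$ and let $\chi$ be the $p$-adic cyclotomic character. Let $\pi$ be the pro-$p$ completion of the fundamental group of $\mathbb C\setminus S$, based at the tangent vector $1$ at $0$. It is a free pro-$p$ group on loops $x_s$ around the points $s\in S$. Paths are composed from left to right, so the set of pro-$p$ paths from $0$ to $b$ is $\Pi=\pi\gamma$.

The group $G_K$ acts continuously and compatibly on $\pi$ and $\Pi$. Define $c(g)\in\pi$ by $g(\gamma)=c(g)\gamma$. If we identify $\Pi$ with $\pi$ by means of $\gamma$, the action on $\Pi$ becomes
\[
g*u=g(u)\,c(g).
\]
We use the following standard facts \cite{De89,AI,Ih}.
\begin{enumerate}[label=\textnormal{(G\arabic*)}]
\item The exponent of $x_s$ in the image of $c(g)$ in $\pi^{\mathrm{ab}}$ is a Kummer cocycle of $b$ if $s=0$, and of $1-b/s$ if $s\neq0$.
\item We have $g(x_s)=c_s(g)\,x_s^{\chi(g)}\,c_s(g)^{-1}$. Here $c_0=1$, and for $s\neq0$ the element $c_s(g)$ is defined like $c(g)$, using a path to the tangent vector $-1$ at $s$. The exponents of $c_s(g)$ in $\pi^{\mathrm{ab}}$ are Kummer cocycles of elements of the group generated by the nonzero differences of elements of $S$.
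\item For $S=\{0,1\}$ and the straight path, $c_1(g)\in[\pi,\pi]$, and
\[
c_1(g)\equiv[x_0,x_1]^{\pm(\chi(g)^2-1)/24}\pmod{[\pi,[\pi,\pi]]}.
\]
\item If the triple is good, the action on $\Pi$ is unramified at the finite primes not above $p$.
\end{enumerate}

Let $I$ be the augmentation ideal of $\F_p[[\pi]]$. The associated graded ring is the free associative algebra $\F_p\langle X_s\mid s\in S\rangle$, where $X_s$ is the class of $x_s-1$. The \emph{leading term} of $u\in I^m\setminus I^{m+1}$ is its class in $I^m/I^{m+1}$. We extend the action $*$ linearly to $\F_p[[\pi]]$ and $\Z_p[[\pi]]$.

\begin{defn}
Let $d\geq1$ and $U\in I^d/I^{d+1}$. We say that $g\in G_K$ has \emph{symbol} $U$ if
\[
(g-1)*u\equiv uU\pmod{I^{m+d+1}}\qquad\text{for all }m\geq0\text{ and }u\in I^m.
\]
\end{defn}

\begin{lem}\label{lem:symbol}
\begin{enumerate}
\item If $c(g)\equiv1+U\pmod{I^{d+1}}$ and $g(x_s)\equiv x_s\pmod{I^{d+2}}$ for all $s$, then $g$ has symbol $U$.
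\item If $g_1,\dots,g_r$ have nonzero symbols $U_1,\dots,U_r$, then $(g_r-1)\cdots(g_1-1)*1$ has leading term $U_1\cdots U_r$.
\item If $g$ and $h$ have symbols $U$ and $V$, then $g^p$ has symbol $U^p$ and $ghg^{-1}h^{-1}$ has symbol $VU-UV$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), write $(g-1)*u=u(c(g)-1)+(g(u)-u)c(g)$ and note that $g(u)-u\in I^{m+d+1}$ for $u\in I^m$. Part (ii) follows by induction on $r$. For (iii), use the identities $g^p-1=(g-1)^p$ and
\[
ghg^{-1}h^{-1}-1=\bigl((g-1)(h-1)-(h-1)(g-1)\bigr)g^{-1}h^{-1}
\]
in $\F_p[G_K]$, and the fact that $g$ and $h$ act trivially on each $I^m/I^{m+1}$.
\end{proof}

\section{Group-theoretic restatement}

In this section we translate the linear independence of motivic iterated integrals into a property of the Galois orbit of the path.

\subsection{Motivic relations and Galois orbits}

Keep the triple $(K,S,b)$. Let $J$ be the augmentation ideal of $\Z_p[[\pi]]$, and let
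\[
O=\sum_{g\in G_K}\Z_p\,c(g)\ \subset\ \Z_p[[\pi]]
\]
be the span of the orbit. Let $(\omega_s)_{s\in S}$ be the basis dual to the basis $(x_s)$ of $\pi^{\mathrm{ab}}$. A word of length $k$ in the $\omega_s$ is then a linear form on $J^k/J^{k+1}=(\pi^{\mathrm{ab}})^{\otimes k}$. We put $I^{\mot}(\omega_{a_1}\cdots\omega_{a_k})=I^{\mot}_\gamma(0;a_1,\dots,a_k;b)$ and extend linearly.

\begin{prop}\label{prop:restate}
Let $k\geq0$.
\begin{enumerate}
\item The rank of the image of $O$ in $\Z_p[[\pi]]/J^{k+1}$ is at most the dimension of the $\Q$-span of the $I^{\mot}(w)$, where $w$ runs over the words of length at most $k$.
\item If $w$ is a $\Q$-linear combination of words of length $k$ and $I^{\mot}(w)=0$, then $w$ vanishes on the image of $O\cap J^k$ in $J^k/J^{k+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Sections 3 and 4]{DG}, the functions of length at most $k$ on the unipotent path space from $0$ to $b$ form a mixed Tate motive $M_k$ over $K$. It has the following realizations.
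\begin{itemize}
\item Its canonical realization $\omega(M_k)$ is the span of the words of length at most $k$.
\item Its $p$-adic realization is $\mathrm{Hom}(\Z_p[[\pi]]/J^{k+1},\Q_p)$, with the Galois action dual to $*$. It is identified with its Betti realization $\omega_B(M_k)$ tensored with $\Q_p$.
\end{itemize}
Moreover $M_k/M_{k-1}=H^1(\mathbb A^1\setminus S)^{\otimes k}$ is a sum of copies of $\Q(-k)$, indexed by the words of length $k$. By definition, $I^{\mot}(w)$ is the function $\varphi\mapsto\langle\varphi(w),\gamma\rangle$ on the scheme $\mathrm{Isom}^\otimes(\omega,\omega_B)$.

This scheme is a torsor under an extension of $\mathbb G_m$ by a prounipotent group, so it has a rational point $\varphi_0$. For $g\in G_K$, the composite $g^{-1}\circ\varphi_0$ is a $\Q_p$-point, and the value of $I^{\mot}(w)$ there is $\langle\varphi_0(w),c(g)\rangle$. Hence $I^{\mot}(w)=0$ implies that $\varphi_0(w)$ vanishes on $O$.

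Since $\varphi_0$ is an isomorphism, this gives (i). If $w$ has length $k$, the restriction of $\varphi_0(w)$ to $J^k/J^{k+1}$ is a nonzero multiple of $w$, by the description of $M_k/M_{k-1}$. This gives (ii).
\end{proof}

\begin{cor}\label{cor:open}
If the orbit $G_K\gamma$ is open in $\Pi$, then the elements \eqref{eq:words} are linearly independent.
\end{cor}

\begin{proof}
The set $c(G_K)$ is a neighborhood of $1$. So it contains an open subgroup, which contains $x_s^{p^m}$ for all $s$ and some $m$. Hence $O$ contains all products of the elements $x_s^{p^m}-1$. These elements are congruent to $p^m(x_s-1)$ modulo $J^2$, so $O$ has full rank in each $\Z_p[[\pi]]/J^{k+1}$. Now apply Proposition \ref{prop:restate} (i).
\end{proof}

\subsection{Passing to a covering}

Let $f$ be a $p$-covering of a triple $(K_0,S_0,b_0)$, and let $S$ and $b$ be as in Theorem \ref{thm:main}. Let $K$ contain $K_0$, $S$ and $b$. The zeros and poles of $f$ lie in $S\cup\{\infty\}$, so $f\in K(z)$ by our normalization. We write $\pi_0$ and $\Pi_0$ for the objects attached to $(K_0,S_0,b_0)$.

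\begin{lem}\label{lem:cover}
The map $f$ induces $G_K$-equivariant open embeddings $\pi\subset\pi_0$ and $\Pi\subset\Pi_0$. If $(K_0,S_0,b_0)$ is good, the elements \eqref{eq:words} lie in $\cH(K,p)$.
\end{lem}

\begin{proof}
The normalization $f(z)=z^e+O(z^{e+1})$ means that $f$ respects the tangential base points. So the induced maps are $G_K$-equivariant. The topological fundamental group of $\mathbb C\setminus S$ is a subgroup of that of $\mathbb C\setminus S_0$, and it contains a normal subgroup of $p$-power index. Therefore its pro-$p$ completion is its closure in $\pi_0$, which is open.

If the triple is good, the action on $\Pi\subset\Pi_0$ is unramified outside $p$ by (G4). The same then holds for the $p$-adic realization of $M_k$. A mixed Tate motive is unramified at a prime not above $p$ if and only if its $p$-adic realization is unramified there \cite[Section 1]{DG}. So $M_k$ is a motive over $\cO_K[\frac1p]$.
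\end{proof}

\section{The lowest level}

In this section we determine the Galois orbit before any covering is taken.

\begin{prop}\label{prop:transitive}
Let $(K,S,b)$ be a $p$-independent triple. For each $s\in S$ there is an element $g_s\in G_K$ with symbol $X_s$. Moreover, $G_K$ acts transitively on $\Pi$.
\end{prop}

\begin{proof}
Modulo $\Delta$ we have $1-b/s\equiv b-s$. By (G1) and Kummer theory, there is therefore $g_s\in G_K$ which fixes the $p$-th roots of all elements of $\Delta$ and satisfies $c(g_s)\equiv1+X_s\pmod{I^2}$.

By (G2), $c_{s'}(g_s)\equiv1\pmod{I^2}$ for all $s'\in S$. We also have $\chi(g_s)\equiv1\pmod q$ and $x_{s'}^q-1=(x_{s'}-1)^q\in I^3$, since $q\geq3$. Hence $g_s(x_{s'})\equiv x_{s'}\pmod{I^3}$. By Lemma \ref{lem:symbol} (i), $g_s$ has symbol $X_s$.

By Lemma \ref{lem:symbol} (ii), every monomial in the $X_s$ is the leading term of a linear combination of the $c(g)$. Thus $c(G_K)$ spans $\F_p[[\pi]]/I^m$ for every $m$. If $Q$ is a finite quotient of $\pi$, then $\F_p[Q]$ is a quotient of one of these rings. So the image of $c(G_K)$ in $Q$ spans $\F_p[Q]$, which means that it is all of $Q$. As $c(G_K)$ is compact, it equals $\pi$.
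\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Let $K=\Q(\mu_q)$ and $G=\Gal(\Omega_p/K)$. The field $K$ has class number one, and $\zeta_q,\zeta_q-1$ form a basis of $\cO_K[\frac1p]^\times$ modulo $p$-th powers. Since $-1$ is a $p$-th power, the triple $(K,\{0,1\},\zeta_q)$ is good and $p$-independent. Also, the Frattini quotient of $G$ is dual to the span of $\zeta_q$ and $\zeta_q-1$. So the elements $g_0,g_1$ of Proposition \ref{prop:transitive} generate $G$ topologically.

By (G2), $G_K$ acts trivially on each $I^m/I^{m+1}$. Hence it acts on $\Pi$ through a pro-$p$ group, and by (G4) through $G$.

Let $F$ be the free pro-$p$ group on $g_0,g_1$. By Lemma \ref{lem:symbol} (ii), the map
\[
\F_p[[F]]\longrightarrow\F_p[[\pi]],\qquad h\longmapsto h*1,
\]
respects the augmentation filtrations and is bijective on the associated graded spaces. So it is injective. The composite of the surjections $F\to G\to\Pi$ is then injective, and $G\to\Pi$ is a bijection.
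\end{proof}

The proof also shows that $F\simeq G$, which is well known.

\begin{proof}[Proof of Corollary \ref{cor:AI}]
The group $\Gal(\bar\Q/\Omega_p)$ acts trivially on $\Pi$, hence on $\pi$. Conversely, suppose that $g$ acts on $\pi$ as conjugation by an element $u$. Then $\chi(g)=1$. The centralizer of $x_s$ is $x_s^{\Z_p}$, so (G2) gives $u\in x_0^{\Z_p}$ and $c_1(g)\in u\,x_1^{\Z_p}$. Since $c_1(g)\in[\pi,\pi]$, we get $u=c_1(g)=1$. Thus $g$ fixes every pro-$p$ path between the tangential base points at $0$ and $1$.

As in Lemma \ref{lem:cover}, the covering $z\mapsto z^q$ shows that $g$ fixes every pro-$p$ path on $\mathbb G_m\setminus\mu_q$ from $0$ to a tangential base point at $\zeta_q$. Filling in the punctures in $\mu_q\setminus\{1\}$ maps these paths equivariantly onto $\Pi$. So $g$ acts trivially on $\Pi$, and it is trivial on $\Omega_p$ by Theorem \ref{thm:simple}.
\end{proof}

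\section{Proof of main theorems}

\subsection{The totally imaginary case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K$ be a number field containing $K_0$, $S$ and $b$. By Proposition \ref{prop:transitive}, $G_{K_0}$ is transitive on $\Pi_0$. Its open subgroup $G_K$ has finitely many orbits on $\Pi_0$. They are closed, hence open. By Lemma \ref{lem:cover}, the orbit $G_K\gamma$ is open in $\Pi$, and (i) follows from Corollary \ref{cor:open}.

In (ii), the field $K$ contains $\mu_q$, so it is totally imaginary. By (i) and Lemma \ref{lem:cover}, we have $(\#S)^k$ independent elements of $\cH_k(K,p)$. By Lemma \ref{lem:dim} (i), this space has dimension $([K:\Q]/2+1)^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
In each row we have $[K:\Q]=2(\#S-1)$. It remains to give the triple and the covering, and to check that $K$ has one prime above $p$.

Rows (a) and (c) come from $f(z)=z^n$ and the triple $(\Q(\mu_q),\{0,1\},b_0)$, where $b_0$ is a generator of $\mu_q$ or is $1-\zeta_q$. As in the proof of Theorem \ref{thm:simple}, these triples are good and $2$- or $3$-independent.

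Row (d) comes from the triple $(\Q(i),\{0,1\},i)$ and
\[
f(z)=\frac{16z^2}{(z^2+4)^2}=1-\Bigl(\frac{z^2-4}{z^2+4}\Bigr)^2,
\]
which is a Galois covering with group $(\Z/2\Z)^2$. The point $b$ satisfies $4b/(b^2+4)=\zeta_8$, so $f(b)=i$.

In these three rows $K\subset\Omega_p$. The extension $\Omega_p/\Q(\mu_q)$ is totally ramified above $p$. Indeed, otherwise an inertia group would lie in a subgroup of index $p$, and $\Q(\mu_q)$ would have an unramified cyclic extension of degree $p$.

Row (b) comes from $f(z)=z^n$ and the triple $(\Q(\mu_{12}),\{0,1,\zeta_6\},i)$. Here $\Delta=\mu_6$ consists of squares. The elements $b_0-s$ are $i$, $i-1$ and $\zeta_6(\zeta_{12}-1)$. The second is a uniformizer above $2$ and the others are units, so the triple is good.

To see that it is $2$-independent, note that $i$ is not a square in $\Q(\mu_{12})$. If $u=i^e\zeta_6(\zeta_{12}-1)$, then $u/\bar u$ has order $12$, whereas $u/\bar u\in\mu_6$ when $u$ is the square of a unit. So $u$ is not a square. Finally, $2$ is inert in $\Q(\mu_3)$, so $\Q(\mu_{12n})$ has one prime above $2$.
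\end{proof}

\begin{rem}\label{rem:depth}
Row (a) also gives Hirose's basis of the coradical graded pieces $\gr^C_d\cA_k$, where $\cA=\cH(K,p)/(2\pi i)^{\mot}\cH(K,p)$. Multiplying all points by $b^{-1}$, we see that $\cA$ is spanned by the classes $I^{\mathfrak a}(0;a_1,\dots,a_k;1)$ with $a_j\in\{0\}\cup b^{-1}\mu_n$. By the shuffle product and $I^{\mathfrak a}(0;0;1)=0$, the words with $a_1\neq0$ suffice.

There are $\binom{k-1}{d-1}n^d$ such words of weight $k$ and depth $d\geq1$, and this number is $\dim\gr^C_d\cA_k$. Hence they form a basis of $\cA$. Those of depth at most $d$ lie in $C_d\cA$ \cite[Section 2]{Hi}. So those of depth $d$ give a basis of $\gr^C_d\cA$.
\end{rem}

\subsection{The real case}

We now prove Theorem \ref{thm:real}. Let $p=2$ and $N=4n$. The field $K=\Q(\cos\frac{2\pi}N)$ is totally real of degree $n$, with one prime above $2$. Define $d_k$ by
\[
\sum_{k\ge0}d_kt^k=\frac1{1-nt-t^2}.
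\]
Then $d_k$ is the number of words of length $k$ in Theorem \ref{thm:real}. By Lemma \ref{lem:dim} (ii), it is also $\dim\cH^+_k(K,2)$.

We start from the good triple $(\Q,\{0,1\},\frac12)$. It is not $2$-independent, so we need a finer description of the orbit. Define $f\in\Q[z]$ by
\[
f(n^2\sin^2\theta)=\sin^2(n\theta).
\]
This polynomial has degree $n$, is unramified outside $\{0,1,\infty\}$, and satisfies $f(z)=z+O(z^2)$. We have $S=n^2\Sigma_N$. The ramification index is $1$ at the two end points $0$ and $n^2$, and $2$ at the other points of $S$. We take $b=n^2\sin^2\frac\pi N$ and the straight path $\gamma$, which $f$ maps to the straight path from $0$ to $\frac12$.

The words in Theorem \ref{thm:real} do not begin with $0$, so their integrals are unchanged when all points are multiplied by $n^2$. We therefore work with $S$ and $b$, and we write $\omega_1$ for the letter attached to the end point $n^2$. By Lemma \ref{lem:cover}, and since $\gamma$ is real,
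\begin{equation}\label{eq:inH}
I^{\mot}(w)\in\cH^+(K,2)\qquad\text{for every word }w.
\end{equation}

Let $x_0,x_1\in\pi_0$ be the standard loops along the segment $[0,1]$, and put
\[
x=x_0x_1,\qquad y=x_0,\qquad w_0=xyxy^{-1},\qquad w_{i+1}=xw_ix^{-1}w_i^{-1}.
\]
Thus $x$ is a loop around $\infty$. From now on, $I$ is the augmentation ideal of $\F_2[[\pi_0]]$, and leading terms and symbols refer to $I$. They lie in $\F_2\langle X,Y\rangle$, where $X=X_0+X_1$ and $Y=X_0$. On the other hand, $J$ and $O$ refer to the subgroup $\pi\subset\pi_0$ and to $G_K$.

The leading terms of $x^n-1$ and $w_i-1$ are
\[
Z=X^n,\qquad W_0=X^2+[X,Y],\qquad W_i=(\ad X)^{i+1}Y\quad(i\geq1).
\]
Since $n$ is a power of $2$, we have
\begin{equation}\label{eq:last}
W_{n-1}=ZY+YZ+\delta_{n,1}Z^2.
\end{equation}

\begin{lem}\label{lem:schreier}
The map $f$ is a $2$-covering, and the following statements hold.
\begin{enumerate}
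\item The group $\pi$ is free on $x^n,y,w_0,\dots,w_{n-2}$.
\item The elements $Z,Y,W_0,\dots,W_{n-2}$ freely generate a subalgebra of $\F_2\langle X,Y\rangle$.
\item Consider the basis of $\mathrm{Hom}(\pi,\F_2)$ dual to \textup{(i)}. The elements dual to $x^n$ and $y$ are $\omega_1$ and $\omega_0+\omega_1$. The elements dual to $x^n,w_0,\dots,w_{n-2}$ span the same space as the $\omega_s$ with $s\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The preimages of $\sin^2\alpha$ are the points $n^2\sin^2\frac{\alpha+\pi j}n$ with $j\in\Z/n\Z$. The loops $x_0$ and $x_1$ act by $j\mapsto-j$ and $j\mapsto-1-j$. So the monodromy group is a dihedral $2$-group, $x$ acts by translation by $\pm1$, and $\pi$ is the stabilizer of $0$.

Schreier's method, with the transversal $\{x^i\mid0\le i<n\}$, shows that $x^n$ and the elements $y_i=x^iyx^i$ $(0\leq i<n)$ form a basis of $\pi$. Since $y_{i+1}y_i^{-1}=x^iw_0x^{-i}$, another basis consists of $x^n$, $y$ and the $x^iw_0x^{-i}$ $(0\leq i\leq n-2)$. In $\pi^{\mathrm{ab}}$, the $w_i$ are obtained from these conjugates by a unitriangular substitution. This proves (i).

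Order the monomials of a given degree first by their degree in $Y$, and then lexicographically with $X>Y$. The largest monomials of the elements in (ii) are $X^n,Y,XY,\dots,X^{n-1}Y$. None of them is a prefix of another, which proves (ii).

We have $w_0=x_0(x_1x_0^2x_1^{-1})x_1^2x_0^{-1}$. So each $w_i$ is a product of conjugates of $x_0^{\pm2}$ and $x_1^{\pm2}$. In $\pi$, such a conjugate winds once around a ramified point of $S$, or twice around an end point. Hence $\omega_0$ and $\omega_1$ vanish on $w_i$ modulo $2$. Every $\omega_s$ takes the value $1$ on $x^n$, and $\omega_s(y)=\delta_{s,0}$. This proves (iii).
\end{proof}

By (i), $\Z_2[[\pi]]$ is the ring of noncommutative power series in
\[
\mathsf Z=x^n-1,\qquad\mathsf Y=y-1,\qquad\mathsf W_i=w_i-1\quad(0\leq i\leq n-2),
\]
and $J^k$ consists of the series whose monomials all have length at least $k$. Part (ii) gives the following rule.
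\begin{itemize}
\item[($*$)] The leading term of a nonzero series in $\F_2[[\pi]]$ is obtained by substituting $Z,Y,W_i$ for $\mathsf Z,\mathsf Y,\mathsf W_i$, and keeping the monomials of least degree in $X,Y$.
\end{itemize}

\begin{lem}\label{lem:elements}
The group $G_K$ contains elements with symbols $Z,W_0,\dots,W_{n-1}$.
\end{lem}

\begin{proof}
Choose $g\in G_\Q$ with $\chi(g)=5$. Then $g(\sqrt2)=-\sqrt2$, so $c(g)\equiv1+X\pmod{I^2}$ by (G1). By (G2) and (G3), $g(x_s)\equiv x_s\pmod{I^3}$ for $s=0,1$. Hence $g$ has symbol $X$.

Since $\sqrt[4]2\notin\Q(\mu_{2^\infty})$, we can choose $h\in G_\Q$ with $\chi(h)=1$ and $h(\sqrt[4]2)=-\sqrt[4]2$. By (G3), $c_1(h)\equiv1\pmod{I^3}$, so $h(x_s)\equiv x_s\pmod{I^4}$. By (G1), both exponents of $c(h)$ in $\pi_0^{\mathrm{ab}}$ are congruent to $2$ modulo $4$. Therefore
\[
c(h)\equiv1+X^2+\epsilon[X,Y]\pmod{I^3}\qquad\text{for some }\epsilon\in\F_2.
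\]
The element $h$ lies in $G_K$ for every $n$, so $c(h)\in\pi$ for every $n$ by Lemma \ref{lem:cover}. Apply ($*$) with $n=4$. It shows that $X^2+\epsilon[X,Y]$ is a linear combination of $Y^2$ and $W_0$. Hence $\epsilon=1$, and $h$ has symbol $W_0$.

Put $h_0=h$ and $h_{i+1}=gh_ig^{-1}h_i^{-1}$. The elements $g^n$ and $h_i$ fix $\mu_{4n}$, so they lie in $G_K$. By Lemma \ref{lem:symbol} (iii), their symbols are $Z$ and $W_i$.
\end{proof}

Call a monomial in $\mathsf Z,\mathsf Y,\mathsf W_i$ \emph{admissible} if each $\mathsf Y$ in it is immediately preceded by $\mathsf Z$. We use the same term for monomials in $Z,Y,W_0,\dots,W_{n-2}$. There are $d_k$ admissible monomials of length $k$. Let
\[
\rho_k:\Z_2[[\pi]]\longrightarrow\Z_2^{\,d_0+\dots+d_k}
\]
be the map which records the coefficients of the admissible monomials of length at most $k$.

\begin{lem}\label{lem:onto}
The restriction of $\rho_k$ to $O$ is surjective.
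\end{lem}

\begin{proof}
Consider the words $v$ in the letters $Z,W_0,\dots,W_{n-1}$. Give $W_{n-1}$ length $2$ and the other letters length $1$. Using \eqref{eq:last}, expand $v$ as a polynomial $\tilde v$ in the free variables $Z,Y,W_0,\dots,W_{n-2}$. All its monomials have the same length as $v$.

Replacing each $W_{n-1}$ by $ZY$ gives an admissible monomial $m(v)$ of $\tilde v$. The map $v\mapsto m(v)$ is a bijection onto the admissible monomials. Every other monomial of $\tilde v$ has either fewer letters $Y$, or equally many with a smaller sum of positions. Hence the matrix of the admissible coefficients of the $\tilde v$ is unitriangular. So every nontrivial linear combination of the $\tilde v$ contains an admissible monomial.

By Lemmas \ref{lem:elements} and \ref{lem:symbol} (ii), there is $u_v\in O$ whose reduction modulo $2$ has leading term $\tilde v$. Let $u$ be a nontrivial $\F_2$-linear combination of the reductions of the $u_v$, with $v$ of length at most $k$. Its leading term is a nontrivial combination of the corresponding $\tilde v$, so it contains an admissible monomial of length at most $k$. By ($*$), this monomial occurs in $u$.

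Thus the $d_0+\dots+d_k$ vectors $\rho_k(u_v)$ are linearly independent modulo $2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $k\geq1$. The image of $O$ in $\Z_2[[\pi]]/J^k$ is torsion-free. By Proposition \ref{prop:restate} (i) and \eqref{eq:inH}, its rank is at most $d_0+\dots+d_{k-1}$. By Lemma \ref{lem:onto}, the map $\rho_{k-1}$ is therefore injective on this image. In other words,
\[
O\cap\ker\rho_{k-1}=O\cap J^k.
\]
Now apply Lemma \ref{lem:onto} to $\rho_k$. It shows that the coefficients of the admissible monomials of length $k$ map $O\cap J^k$ onto $\Z_2^{d_k}$.

These coefficients are linear forms on $J^k/J^{k+1}$. By Lemma \ref{lem:schreier} (iii), modulo $2$ they span the same space as the words of length $k$ made of the blocks $\omega_s$ $(s\neq0)$ and $\omega_1(\omega_0+\omega_1)$. Replacing the last block by $\omega_1\omega_0$ does not change the span, and gives the $d_k$ words of the theorem.

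So these words are linearly independent as forms on $O\cap J^k$, modulo $2$ and hence over $\Q$. By Proposition \ref{prop:restate} (ii), their motivic iterated integrals are linearly independent. They lie in $\cH_k^+(K,2)$, which has dimension $d_k$, so they form a basis.
\end{proof}

\section{Some observations for other fields and levels}\label{sec:obs}

\subsection{General subfields of $\Omega_2$}

In view of Theorem \ref{thm:simple}, one might hope that every number field $K\subset\Omega_2$ has a punctured line, with $K$-rational punctures and good reduction outside $2$, which gives all of $\cH(K,2)$. This is false.

\begin{prop}
There are infinitely many number fields $\Q(i)\subset K\subset\Omega_2$ with the following property. If $T\subset K$ is a finite set whose nonzero differences are units of $\cO_K[\frac12]$, then the motivic Galois group of $\cO_K[\frac12]$ does not act faithfully on the motivic fundamental groupoid of $\mathbb A^1\setminus T$ based at the points of $T$.
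\end{prop}

\begin{proof}
The abelianization of $\Gal(\Omega_2/\Q(i))$ is $\Z_2^2$, so its quotient by the Frobenius element at $2+i$ is infinite. Hence there are fields $K\subset\Omega_2$ of arbitrarily large degree $2r$ which contain $i$ and have a prime of norm $5$. For such a field, $T$ injects into $\F_5$.

An element of the unipotent motivic Lie algebra respects the composition of paths and kills the loops at the base points (see \cite[Section 5]{DG}). So its action is determined by its effect on the canonical paths from one point of $T$ to the others. This effect is given by at most four Lie series in at most five letters. Thus the image of the Lie algebra has dimension at most $4\cdot5^k$ in degree $k$. The Lie algebra itself is free, with $r$ generators in degree one. So the action is not faithful if $r\geq6$.
\end{proof}

\subsection{The levels $2\cdot5^m$}

The triple $(\Q(\mu_5),\{0,\pm1\},\zeta_5)$ is $5$-independent. Indeed, $1+\zeta_5$ is a fundamental unit, so $\zeta_5$, $\zeta_5-1$, $\zeta_5+1$ and $2$ are independent modulo fifth powers. Let $N=10n$ with $n$ a power of $5$. By Theorem \ref{thm:main} (i), the level $N$ integrals
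\[
I^{\mot}_\gamma(0;a_1,\dots,a_k;\zeta_{5n})\qquad(a_1,\dots,a_k\in\{0\}\cup\mu_{2n})
\]
are linearly independent. Their number is $(2n+1)^k=\dim\cH_k(\Q(\mu_{5n}),5)$. However, the triple has bad reduction at $2$, so we do not obtain a spanning statement.

\subsection{Cases left open}

We do not know whether Theorem \ref{thm:hirose} extends to all the levels $2\cdot5^m$, or to all the levels $2^a3^b$, for which Hirose conjectured the weight $2$ case \cite[Section 6]{Hi}. We also have no analogue of Theorem \ref{thm:real} for the real subfields of $\Q(\mu_{3^m})$.

\end{document}
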